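\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\gh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title[Vlasov--Poisson for infinitely many electrons]{The Vlasov--Poisson equation for infinitely many electrons:\\ derivation from the Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

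\begin{document}

\begin{abstract}
We derive the three-dimensional Vlasov--Poisson equation
$$\partial_tf+p\cdot\nabla_xf-\nabla(w*\rho_f)\cdot\nabla_pf=0$$
from the many-body Schr\"odinger dynamics of the electron gas at high density. The Coulomb potential $w$ is not cut off, at short or at long distances. The error per unit volume is bounded independently of the volume, so the thermodynamic limit may be taken first. The initial state can be the exact interacting Gibbs state or ground state in an external potential. At positive temperature the result holds for large data and all times. At zero temperature it holds as long as the density of states at the Fermi surface stays bounded. The proof uses a time-dependent version of the relative free energy of Lewin and Sabin, and a Lieb--Thirring inequality at positive density for the fluctuations of an arbitrary many-body state.
\end{abstract}

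\maketitle
\tableofcontents

\section{Introduction}

The Vlasov--Poisson equation
\begin{equation}\label{eq:VP}
\left\{\begin{array}{l}
\partial_tf+p\cdot\nabla_xf+E\cdot\nabla_pf=0,\\[0.1cm]
E=-\nabla\phi,\qquad \phi=w*\rho_f,\qquad \rho_f=\int_{\R^3}f\,dp,
\end{array}\right.
\end{equation}
is the standard model for the collective motion of electrons in a metal or a plasma. Here $f(t,x,p)$ is the density in phase space and $w$ is the Coulomb potential. Screening, plasma oscillations and Landau damping are usually explained on the basis of~\eqref{eq:VP}.

The electrons themselves obey the Schr\"odinger equation
\begin{equation}\label{eq:Schr}
\boxed{\ i\hbar\,\partial_t\Gamma=[H,\Gamma],\qquad H=\sum_j-\frac{\hbar^2}2\Delta_{x_j}+h^3\sum_{j<k}w(x_j-x_k),\ }
\end{equation}
where $h=2\pi\hbar$ and $\Gamma$ is a fermionic state. We omit the spin. Consider~\eqref{eq:Schr} on a torus of side $L$ with a neutralizing background, and with about $h^{-3}$ particles per unit volume. For fixed $L$, the limit $\hbar\to0$ is the usual mean-field limit for fermions, in which $\hbar\sim N^{-1/3}$. The small parameters have a physical origin. Dilating lengths by $2\pi^2\hbar$ turns $H$ into a multiple of the jellium Hamiltonian in atomic units, at a density of order $\hbar^{-6}$. Thus $\hbar\to0$ is the high density limit, our unit of length is the screening length, and our unit of time is the plasma period. A macroscopic sample corresponds to taking $L\to\infty$ \emph{before} $\hbar\to0$.

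We prove that~\eqref{eq:Schr} converges to~\eqref{eq:VP} in this regime, with the exact Coulomb potential. The same proof covers a finite cloud of electrons in $\R^3$.

For finite systems and smooth potentials, the Vlasov equation was derived from~\eqref{eq:Schr} by Narnhofer and Sewell~\cite{NS} and by Spohn~\cite{Spohn}. The more precise Hartree and Hartree--Fock equations were derived in~\cite{EESY,BPS,BJPSS}. Porta, Rademacher, Saffirio and Schlein~\cite{PRSS} treated the Coulomb potential under a hypothesis on the Hartree--Fock solution, which they could verify for translation-invariant states. Chong, Lafleche and Saffirio~\cite{CLS} treated mixed states with potentials $|x|^{-a}$. On times of order one they need $a<1/2$ or a cut-off. The Coulomb force has also been handled for monokinetic limits, by Serfaty and Duerinckx~\cite{Serfaty} in classical mechanics and by Golse and Paul~\cite{GP} in quantum mechanics. In our scaling the Pauli principle excludes such limits. The passage from Hartree to Vlasov is a one-body problem, for which we refer to~\cite{LPaul,LS2}.

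Less is known for extended systems. Fresta, Porta and Schlein~\cite{FPS} obtained bounds independent of the volume for smooth short-range potentials and, with the non-relativistic kinetic energy, for short times. The results~\cite{GS,Seiringer,BLPS} on dense gases in the thermodynamic limit concern equilibrium energies. We know of no earlier derivation of~\eqref{eq:VP} with the Coulomb force which is uniform in the volume.

Our starting point is the work of Lewin and Sabin~\cite{LS} on the Hartree equation for infinitely many particles. They view a homogeneous gas as the minimizer of a free energy, and they measure a perturbation by its \emph{relative free energy}. This quantity is conserved. It also controls the density of the perturbation, by the Lieb--Thirring inequality at positive density of~\cite{FLLS}, which they extend to positive temperature with a layer-cake formula.

We apply this idea to a reference state that moves. Write the solution of~\eqref{eq:VP} in the Fermi--Dirac form
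\begin{equation}\label{eq:FD}
f=F_\theta(K),\qquad F_\theta(K)=\frac1{1+e^{K/\theta}},\qquad F_0(K)=\one(K<0),
\end{equation}
where $K(t,x,p)$ is transported by the flow. At each time, $f$ minimizes the free energy of an ideal gas with dispersion relation $K$. Let $m$ be a second solution, with field $E_m$. Let $\cF$ be its free energy relative to $f$, including the Coulomb energy $\frac12\int|E_m-E|^2$. A formal computation gives
\begin{equation}\label{eq:formal}
\frac{d\cF}{dt}=\int(E_m-E)\cdot\left(\int(\nabla_pK-p)(m-f)\,dp\right)dx.
\end{equation}
The right side vanishes at equilibrium, which is the conservation law of~\cite{LS}. In general the inner integral is a relative density, and a Lieb--Thirring inequality bounds its $L^2$ norm by $\cF^{1/2}$, apart from the contribution of large momenta. No derivative of $E_m$ appears, and no constant depends on the volume.

For the Schr\"odinger equation, the two factors in~\eqref{eq:formal} are operators and we need the expectation of their product. The main step is therefore a Lieb--Thirring inequality for \emph{second moments} in an arbitrary many-body state (Theorem~\ref{thm:LT}). We prove it by measuring the relevant observable in every small cell. This costs little free energy, and the one-body inequality applies to each outcome. Large momenta are handled by the conservation of energy, and the singularity of $w$ by the Pauli principle.

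Time-dependent relative entropies go back to Yau~\cite{Yau}. They were used for quantum systems in~\cite{NY,GLW}, and for classical Vlasov systems with bounded forces in~\cite{JW}. The modulated Coulomb energy comes from~\cite{Brenier,Serfaty}. Bresch, Jabin and Wang~\cite{BJW} combined the two for first-order diffusions. Equilibrium correlation estimates in the spirit of Theorem~\ref{thm:LT} are due to Graf and Solovej~\cite{GS} and Seiringer~\cite{Seiringer}.

Section~\ref{sec:results} contains the statements. We prove the coercivity of the relative free energy in Section~\ref{sec:ineq} and the commutator estimates in Section~\ref{sec:comm}. They are combined in Section~\ref{sec:proof}. Section~\ref{sec:data} verifies the hypotheses for equilibrium initial states.

\section{Main results for the electron gas}\label{sec:results}

We treat two geometries at once. Points of the phase space $\Lambda\times\R^3$ are written $z=(x,p)$.

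\smallskip
\noindent$\bullet$ \emph{Extended gas.} Here $\Lambda=(\R/L\Z)^3$ with $L\ge1$, and $-\Delta w=\delta_0-L^{-3}$. We set $\cV:=L^3$ and $|z|:=|p|$. The additive constant in $w$ only changes $H$ by a function of the particle number. We fix it by $\int_\Lambda w=1$.

\smallskip
\noindent$\bullet$ \emph{Finite cloud.} Here $\Lambda=\R^3$ and $w=1/(4\pi|x|)$. We set $\cV:=1$ and $|z|^2:=|x|^2+|p|^2$.

\smallskip
A \emph{state} is a density matrix $\Gamma$ on the fermionic Fock space over $L^2(\Lambda)$ which commutes with the particle number $N$. Its one-particle density matrix is $\gamma$, and its entropy is $S(\Gamma)=-\tr\Gamma\log\Gamma$. We write $\Sigma(B)=\sum_jB_j$ for the second quantization of a one-body operator, and $W=h^3\sum_{j<k}w(x_j-x_k)$.

Fix a real radial $\varphi\in C_c^\infty(\R^3)$ with support in the unit ball and $\|\varphi\|_{L^2}=1$. Let
$$\ell=\sqrt\hbar,\qquad \varphi_\ell=\ell^{-3/2}\varphi(\cdot/\ell),\qquad \eta_0=\varphi_\ell^2,\qquad\eta=\eta_0*\eta_0.$$
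The coherent states $\varphi_z(y)=\varphi_\ell(y-x)e^{ip\cdot(y-x)/\hbar}$ define the Husimi function of a state and the quantization of a symbol,
$$m(z)=\langle\varphi_z,\gamma\varphi_z\rangle\in[0,1],\qquad \Op(a)=h^{-3}\int a(z)\,|\varphi_z\rangle\langle\varphi_z|\,dz.$$
A state has \emph{finite energy} if $\int(1+|z|^2)m$ and $\langle W\rangle_\Gamma$ are finite. With the empirical density $\mu=h^3\sum_j\delta_{x_j}$, we let
$$\cE=-\nabla w*\eta*(\mu-\rho_f),\qquad \|\cE\|_\Gamma^2=\int_\Lambda\big\langle|\cE(x)|^2\big\rangle_\Gamma\,dx.$$
Thus $\cE(x)$ is the difference between the microscopic electric field and the Vlasov field, smeared on the scale $\ell$. We measure the error by
\begin{equation}\label{eq:dist}
\dist(\Gamma,f)=\frac1\cV\left(\int|m-f|\,dz+h^3\tr\big(\gamma-\Op(f)\big)^2+\|\cE\|_\Gamma^2\right).
\end{equation}
The last term controls the fluctuations of the field as well as its mean.

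\subsection{Release from equilibrium}

The gas is prepared at equilibrium in an external potential, which is switched off at time zero. Let $V\in C^2(\R^3)$ have bounded second derivatives. For the extended gas, assume that $V$ is $\Z^3$-periodic and that $L$ is an integer. For the finite cloud, assume that $V\ge c|x|^2-C$ with $c>0$. Let
$$f_0=F_\theta\big(|p|^2/2+V(x)\big),\qquad U=V-w*\rho_{f_0}.$$
These relations say that $f_0$ solves the Thomas--Fermi equation in the external potential $U$, which includes the chemical potential.

\begin{theorem}[Vlasov--Poisson dynamics of the electron gas]\label{thm:main}
Let $0\le\theta\le1$, and let $V$, $f_0$ and $U$ be as above. There are a global solution $f$ of~\eqref{eq:VP} with $f(0)=f_0$ and a time $T^*\in(0,\infty]$, both independent of $L$, with the following property.

Let $\Gamma(0)$ minimize $\langle H+\Sigma(U)\rangle_\Gamma-\theta S(\Gamma)$ among states of finite energy. In other words, $\Gamma(0)$ is the Gibbs state if $\theta>0$ and any ground state if $\theta=0$. Then, for every $T<T^*$ and $\hbar\le\hbar_0$, the solution of~\eqref{eq:Schr} satisfies
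$$\sup_{0\le t\le T}\dist\big(\Gamma(t),f(t)\big)\le C\hbar^{1/42}.$$
The constants $C$ and $\hbar_0>0$ depend on $V$, $\theta$ and $T$, but not on $L$.

If $\theta>0$, then $T^*=\infty$.
\end{theorem}

There is no smallness assumption on $V$. At zero temperature, $T^*$ is the supremum of the times up to which the density of states at the Fermi surface is bounded, in the sense of~\eqref{eq:DOS} below. We do not know whether $T^*=\infty$ in that case. We have made no attempt to obtain a good exponent.

The theorem transfers results on~\eqref{eq:VP} to the infinite quantum gas. For instance, if $\theta>0$ and $V$ is a small analytic perturbation of a constant, then $E(t)$ decays exponentially~\cite{MV}. The mean square of the smeared microscopic field then tends to zero when $L\to\infty$, $\hbar\to0$ and $t\to\infty$, in this order.

\subsection{General initial states}

Let $\cL=\partial_t+p\cdot\nabla_x+E\cdot\nabla_p$. We call a solution of~\eqref{eq:VP} \emph{regular on $[0,T]$, with constant $A\ge1$}, if it has the form~\eqref{eq:FD} with $0\le\theta\le1$ and a locally Lipschitz function $K$ such that $\cL K=0$,
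\begin{equation}\label{eq:reg}
\begin{gathered}
\|E(t)\|_{W^{1,\infty}}\le A,\qquad |\nabla_{x,p}K|\le A(1+|z|),\\
|z|^2/A-A\le K\le A(1+|z|^2),
\end{gathered}
\end{equation}
and, for all $t\le T$ and all $x$,
\begin{equation}\label{eq:DOS}
\big|\{p:\ |K(t,x,p)|\le b\}\big|\le Ab\qquad\text{for }\theta\le b\le1.
\end{equation}
When $\theta>0$, condition~\eqref{eq:DOS} follows from~\eqref{eq:reg} after increasing $A$. Proposition~\ref{prop:VP} below provides regular solutions, with $A$ independent of $L$. For $\theta>0$ they include every periodic initial datum which is smooth, takes values in $(0,1)$ and equals a homogeneous Fermi--Dirac distribution for large $|p|$.

Let $s(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$ and
$$\psi(K)=\max_{0\le\lambda\le1}\big(\theta s(\lambda)-K\lambda\big).$$
So $\psi(K)=\theta\log(1+e^{-K/\theta})$ for $\theta>0$, and $\psi(K)=\max(-K,0)$ for $\theta=0$. The \emph{relative entropy} and the \emph{relative Coulomb energy} are
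$$\cH(\Gamma)=\int\big(Km+\psi(K)\big)\,dz-\theta h^3S(\Gamma),\qquad \cD=h^3W-\int\phi\,d\mu+\frac12\int\phi\rho_f.$$
As in~\cite{LS}, $\cH$ includes a factor $\theta$, and at $\theta=0$ it is a relative kinetic energy. The \emph{relative free energy} is
$$\boxed{\ \cF(\Gamma,f)=\cH(\Gamma)+\langle\cD\rangle_\Gamma.\ }$$

\begin{theorem}[Propagation of the relative free energy]\label{thm:stab}
Let $f$ be regular on $[0,T]$ with constant $A$. There are $C$ and $\hbar_0>0$, depending only on $A$ and $T$, such that the following holds for $\hbar\le\hbar_0$. If $\Gamma(0)$ has finite energy and
$$\cF(\Gamma(0),f(0))\le\eps\cV\qquad\text{with}\quad \hbar^{1/14}\le\eps\le1/2,$$
then, for $0\le t\le T$,
\begin{equation}\label{eq:stab}
\cF(\Gamma(t),f(t))\le C\eps\,e^{C|\log\eps|^{3/4}}\,\cV,\qquad \dist(\Gamma(t),f(t))\le C\eps^{1/3}.
\end{equation}
\end{theorem}

The initial state need not be quasi-free, and no commutator bounds are imposed on it. Since the estimates are per unit volume, they describe extensive perturbations. They do not resolve a single localized perturbation of an infinite gas.

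\subsection*{Notation}
In Sections~\ref{sec:ineq}--\ref{sec:proof}, $f$ is a regular solution, $\hbar$ is small, and $c,C>0$ depend only on $A$ and $T$. We write $\omega(z)=1+|z|$, and $\|\cdot\|_1$ is the trace norm. By~\eqref{eq:reg} we have $f\le Ce^{-c|z|^2}$, so $\rho_f$ and $j_f=\int pf\,dp$ are bounded. Let $\rho_\gamma=\langle\mu\rangle_\Gamma$, and let $j_\gamma$ be the current of $\gamma$, also multiplied by $h^3$. We use the elementary relations
\begin{equation}\label{eq:moments}
\begin{gathered}
\int am=h^3\tr(\Op(a)\gamma),\quad \|\Op(a)\|\le\|a\|_{L^\infty},\quad h^3\|\Op(a)\|_1\le\|a\|_{L^1},\\
\int m\,dp=\eta_0*\rho_\gamma,\qquad\int pm\,dp=\eta_0*j_\gamma,\\
\int|p|^2m\,dz=h^3\tr\big(-\hbar^2\Delta+\hbar\|\nabla\varphi\|_{L^2}^2\big)\gamma.
\end{gathered}
\end{equation}
As in~\cite{BPS}, we also use the Pauli principle in the form
\begin{equation}\label{eq:Pauli}
\|\Sigma(B)\|\le\|B\|_1.
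\end{equation}

\section{Inequalities on the relative free energy}\label{sec:ineq}

The time is fixed throughout this section. Quasi-free states maximize the entropy at given $\gamma$. Together with the Berezin--Lieb inequalities~\cite{Berezin,Lieb}, this gives
\begin{equation}\label{eq:BL}
h^3S(\Gamma)\le h^3\tr s(\gamma)\le\int s(m),\qquad h^3\tr s(\Op(f))\ge\int s(f).
\end{equation}
Hence
\begin{equation}\label{eq:Hh}
\cH(\Gamma)\ge\int\gh(m,K)\,dz,\qquad \gh(m,K):=Km-\theta s(m)+\psi(K)\ge0.
\end{equation}

\subsection{One-body Lieb--Thirring inequality}

The first lemma is a semi-classical form of the inequalities in~\cite{FLLS,LS}, for a general dispersion relation. Fix $R_0\ge1$ such that $K\ge c\,\omega^2$ for $|z|\ge R_0$.

\begin{lemma}[Densities and tails]\label{lem:LT}
For every $x$, every $P\ge1$ and every measurable $0\le m\le1$,
\begin{equation}\label{eq:LT1}
\left(\int_{|z|\le P}\omega\,|m-f|\,dp\right)^2\le CP^3\int\gh(m,K)\,dp.
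\end{equation}
For every state with $\int\omega^2m<\infty$ and every $P\ge R_0$,
\begin{equation}\label{eq:tail}
\int_{|z|\ge P}\omega^2(m+f)\le C\cH(\Gamma)+Ce^{-cP^2}\cV,\qquad \int\omega^2m\le C(\cH(\Gamma)+\cV).
\end{equation}
\end{lemma}

\begin{proof}
Since $\gh(f,K)=0$, we have the layer-cake formula
$$\gh(m,K)=\int_0^1|K-\theta s'(\lambda)|\;\big|\one(\lambda<m)-\one(\lambda<f)\big|\,d\lambda.$$
For $b>0$, let $\nu(K,b)$ be the measure of $\{\lambda\in(0,1):|K-\theta s'(\lambda)|\le b\}$. The formula gives
\begin{equation}\label{eq:cake}
b\,|m-f|\le\gh(m,K)+b\,\nu(K,b).
\end{equation}
We have $\nu=\one(|K|\le b)$ if $\theta=0$. If $\theta>0$, then
$$\nu=F_\theta(K-b)-F_\theta(K+b)\le\min(1,2b/\theta)\,e^{-(|K|-b)_+/\theta}.$$
In both cases
$$\nu(K,b)\le \frac{Cb}{b+\theta}\,e^{-|K|/(b+\theta)}\le\frac{Cb}{|K|}.$$
On the bounded region $|z|\le R_0$, condition~\eqref{eq:DOS} extends to all $b\ge\theta$. Therefore
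\begin{equation}\label{eq:DOS2}
\int_{|z|\le R_0}e^{-|K|/b}\,dp\le Cb\qquad\text{for all positive } b\ge\theta.
\end{equation}
Using the first bound on $\nu$ for $|z|\le R_0$ and the second one for $|z|\ge R_0$, we obtain
\begin{equation}\label{eq:nu}
\int_{|z|\le P}\omega\,\nu(K,\tau\omega)\,dp\le CP^3\tau\qquad\text{for all }\tau>0.
\end{equation}
Integrating~\eqref{eq:cake} with $b=\tau\omega$ and optimizing over $\tau$ proves~\eqref{eq:LT1}.

Next, $0\le\psi(K)\le e^{-K}$ for $K\ge0$. Let $|z|\ge R_0$, and let $\widetilde K$ be any number between $c\,\omega^2$ and $C\omega^2$. From $\theta s(m)\le\widetilde Km/2+\psi(\widetilde K/2)$ we get, with new constants,
\begin{equation}\label{eq:far}
c\,\omega^2m-e^{-c\omega^2}\le\widetilde Km-\theta s(m)+\psi(K)\le C\omega^2m+e^{-c\omega^2}.
\end{equation}
The choice $\widetilde K=K$, together with~\eqref{eq:Hh} and $m\le1$, gives~\eqref{eq:tail}.
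\end{proof}

\subsection{Many-body Lieb--Thirring inequality}

For a real symbol $a$, we define the local observable
\begin{equation}\label{eq:X}
X_x[a]=h^3\,\Sigma\big(\Op(\eta_0(x-\cdot)\,a)\big)-\Big(\eta_0*\int af\,dp\Big)(x).
\end{equation}
Its expectation is $\eta_0*\int a(m-f)\,dp$, which Lemma~\ref{lem:LT} controls. The next result controls its second moment.

\begin{theorem}[Lieb--Thirring inequality for fluctuations]\label{thm:LT}
Let $P\ge1$ and $|a|\le\omega\,\one(|z|\le P)$. For every state with $\int\omega^2m<\infty$,
$$\int_\Lambda\big\langle X_x[a]^2\big\rangle_\Gamma\,dx\le CP^3\,\cH(\Gamma)+CP^{13}\hbar\,\cV.$$
\end{theorem}

\begin{proof}
Write $X_x=X_x[a]$ and $B_x=h^3\Op(\eta_0(x-\cdot)a)$. The operator $B_x$ acts in $L^2$ of the ball of radius $2\ell$ around $x$. Integration by parts gives, for every $k$,
\begin{equation}\label{eq:overlap}
|\langle\varphi_z,\varphi_{z'}\rangle|\le C_k\,\one(|x-x'|\le2\ell)\,(1+|p-p'|/\ell)^{-k}.
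\end{equation}
Hence $\|\Op(K)\varphi_z\|\le C\omega(z)^2$. Since $h^3=(2\pi)^3\ell^6$, it follows that
\begin{equation}\label{eq:B}
\|B_x\|\le C\ell^3P,\qquad\|B_x\|_1\le CP^4,\qquad\|\Op(K)B_x\|_1\le CP^6.
\end{equation}
In particular $\|X_x\|\le CP^4$, by~\eqref{eq:Pauli}.

Take a cubic grid in $\Lambda$ with mesh between $5\ell$ and $6\ell$. Let $Z$ be the set of its points at which $X_x\ne0$. In both geometries $|Z|\le CP^3\ell^{-3}\cV$. The operators $X_x$ with $x\in Z$ commute with each other and with $N$.

Choose a real even $\chi\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\chi(\cdot-n)^2=1$. Let $(u_x)_{x\in Z}$ be independent and uniform on $[0,1]$. For $\mathbf n\in\Z^Z$ put
$$M_{\mathbf n}=\prod_{x\in Z}\chi\big(X_x/\ell-u_x-n_x\big),\qquad\pi_{\mathbf n}=\langle M_{\mathbf n}^2\rangle_\Gamma,\qquad\Gamma_{\mathbf n}=\frac{M_{\mathbf n}\Gamma M_{\mathbf n}}{\pi_{\mathbf n}},$$
discarding outcomes of probability zero. Let $\E$ denote the average over $\mathbf n$ with weights $\pi_{\mathbf n}$, and over $(u_x)$. We claim that
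\begin{equation}\label{eq:meas}
\E\,\cH(\Gamma_{\mathbf n})\le\cH(\Gamma)+CP^{10}\hbar\,\cV.
\end{equation}

We first consider the entropy. We have $\Gamma=\sum_{\mathbf n}\Gamma^{1/2}M_{\mathbf n}^2\Gamma^{1/2}$, and the term with index $\mathbf n$ has the same non-zero eigenvalues as $\pi_{\mathbf n}\Gamma_{\mathbf n}$. The entropy of a mixture exceeds the average entropy by at most the Shannon entropy of the weights~\cite{Wehrl}. Each $n_x$ takes at most $CP^4/\ell$ values, so
$$S(\Gamma)\le\E\,S(\Gamma_{\mathbf n})+|Z|\log(CP^4/\ell).$$

We turn to the energy $\int Km$, which is linear in the state. By Plancherel's formula,
$$\int_\R\chi(X-u)\,\Gamma\,\chi(X-u)\,du=\int_\R|\widehat\chi(\xi)|^2\,e^{i\xi X}\Gamma e^{-i\xi X}\,d\xi$$
for every bounded self-adjoint $X$. Here $|\widehat\chi|^2$ is an even probability density with finite variance. The one-particle density matrix of $\E\,\Gamma_{\mathbf n}$ is therefore obtained from $\gamma$ by conjugating with $e^{i\xi B_x/\ell}$ and averaging over $\xi$, successively for each $x\in Z$. In each step we expand to second order in $\xi$. The linear term averages to zero. As $0\le\gamma\le1$, the quantity $h^3\tr(\Op(K)\gamma)$ changes by at most
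$$Ch^3\ell^{-2}\big\|[B_x,[B_x,\Op(K)]]\big\|_1\le Ch^3\ell P^7,$$
by~\eqref{eq:B}. Since $h^3|Z|\le CP^3\ell^3\cV$, the two estimates prove~\eqref{eq:meas}.

In the state $\Gamma_{\mathbf n}$, each $X_x$ with $x\in Z$ takes its values in an interval of length $2\ell$. It also commutes with $M_{\mathbf n}$. Hence
$$\langle X_x^2\rangle_\Gamma=\E\langle X_x^2\rangle_{\Gamma_{\mathbf n}}\le\E\big(\langle X_x\rangle_{\Gamma_{\mathbf n}}\big)^2+\ell^2.$$
Let $m_{\mathbf n}$ be the Husimi function of $\Gamma_{\mathbf n}$. Jensen's inequality and~\eqref{eq:LT1} give
$$\big(\langle X_x\rangle_{\Gamma_{\mathbf n}}\big)^2\le CP^3\ell^{-3}\int_{|x'-x|\le\ell}\int\gh(m_{\mathbf n},K)\,dp\,dx'.$$
The balls are disjoint, so~\eqref{eq:Hh} implies
$$\ell^3\sum_{x\in Z}\langle X_x^2\rangle_\Gamma\le CP^3\,\E\,\cH(\Gamma_{\mathbf n})+CP^3\hbar\,\cV.$$
We insert~\eqref{eq:meas} and average over the translates of the grid.
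\end{proof}

\subsection{Coulomb energy}

We use Onsager's smearing of the charges. By Newton's theorem, the function
$$v=\frac1{4\pi|x|}*(\delta_0-\eta*\eta)$$
is supported in $|x|\le4\ell$ and satisfies $0\le v\le1/(4\pi|x|)$. We regard it as a function on $\Lambda$ and set
$$w_\ell=w-v,\qquad\phi_\ell=w_\ell*\rho_f,\qquad W_v=h^3\sum_{j<k}v(x_j-x_k).$$
Up to an additive constant, $w_\ell$ equals $w*\eta*\eta$. We have $w_\ell(0)\le C/\ell$ and, on the torus, $\int w_\ell\ge0$. Consequently
$$\iint w_\ell(x-y)\,(\mu-\rho_f)(dx)\,(\mu-\rho_f)(dy)=\int|\cE|^2+2q(N),$$
where $q(N)\ge0$ is the contribution of the zero mode, absent in $\R^3$. This gives
\begin{equation}\label{eq:split}
h^3W=\frac12\int|\cE|^2+\int\phi_\ell\,d\mu+h^3W_v+q(N)-\frac{h^6}2w_\ell(0)N-\frac12\int\phi_\ell\rho_f.
\end{equation}
Since $0\le\phi-\phi_\ell=v*\rho_f\le C\hbar$ and $h^3/\ell\le C\hbar$, we obtain the following from~\eqref{eq:split} and~\eqref{eq:tail}.

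\begin{lemma}[Coercivity]\label{lem:coer}
For every state of finite energy,
$$\langle\cD\rangle_\Gamma\ge\frac12\|\cE\|_\Gamma^2-C\hbar\big(\cH(\Gamma)+\cV\big).$$
In particular, $\cH(\Gamma)+\|\cE\|_\Gamma^2\le2\cF(\Gamma,f)+C\hbar\cV$.
\end{lemma}

\section{Commutator estimates with the Coulomb potential}\label{sec:comm}

We now compute the evolution of an observable supported at bounded momenta. The error terms require no information on the correlations of the state at short distances.

\begin{proposition}[Weak form of the Schr\"odinger equation]\label{prop:comm}
Let $P\ge1$. Let $g$ be a smooth real symbol supported in $|z|\le4P$, and put $G=\Op(g)$ and $M=P^{15}\|g\|_{C^7}$. For every state of finite energy,
\begin{multline*}
\frac{i}\hbar\big\langle[h^3H,\Sigma(G)]\big\rangle_\Gamma=\int(p\cdot\nabla_xg+E\cdot\nabla_pg)\,m\,dz\\
+\re\int_\Lambda\Big\langle\cE(x)\cdot h^3\Sigma\big(\Op(\eta_0(x-\cdot)\nabla_pg)\big)\Big\rangle_\Gamma dx+\mathcal R,
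\end{multline*}
where $|\mathcal R|\le CM\ell\big(\int m+\cV^{1/2}\|\cE\|_\Gamma\big)$.
\end{proposition}

\begin{proof}
With $u=y-y'$, the kernel of $G$ is
\begin{gather*}
G(y,y')=\int\check g(x,u)\,\varphi_\ell(y-x)\varphi_\ell(y'-x)\,dx,\\
\check g(x,u)=h^{-3}\int g(x,p)e^{ip\cdot u/\hbar}\,dp.
\end{gather*}
It vanishes for $|u|>2\ell$, so all computations are local and the same in both geometries. Replacing $g$ by $\nabla_pg$ multiplies $\check g$ by $-iu/\hbar$. Set $M_0=P^{13}\|g\|_{C^7}$ and $\kappa_n(u)=\hbar^{-3}(1+|u|/\hbar)^{-n}$. Six integrations by parts in $p$ give
\begin{equation}\label{eq:kernel}
|\partial_x^\alpha(\hbar\partial_u)^\beta\check g(x,u)|\le CM_0\,\kappa_6(u),\qquad|\alpha|\le1,\quad|\beta|\le10.
\end{equation}
The same bound follows for $(\hbar\partial_{y,y'})^\beta G$ with $|\beta|\le10$.

We also need a bound on trace norms. If $B$ has a smooth compactly supported kernel on $\R^3\times\R^3$, then
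\begin{equation}\label{eq:trace}
\|B\|_1\le C\hbar^{-3}\sum_{|\beta|\le8}\iint|(\hbar\partial_{y,y'})^\beta B(y,y')|\,dy\,dy'.
\end{equation}
To see this, scale to $\hbar=1$, localize smoothly in unit cubes of $\R^6$, and expand each piece in a Fourier series on a larger cube. Each term has rank one, and the coefficients decay like $|k|^{-8}$, which is summable over $\Z^6$.

By~\eqref{eq:split}, and up to a function of $N$,
$$h^3H=h^3\,\Sigma\big(-\hbar^2\Delta/2+\phi_\ell\big)+h^3W_v+\frac12\int|\cE|^2.$$
We treat the three terms separately.

\subsubsection*{Step 1. The mean-field term}
The kernel of $\frac i\hbar[-\hbar^2\Delta/2,G]$ is
$$-\frac{i\hbar}2(\nabla_y-\nabla_{y'})\cdot(\nabla_y+\nabla_{y'})G(y,y'),$$
and $(\nabla_y+\nabla_{y'})G$ is the kernel of $\Op(\nabla_xg)$. When the remaining derivative acts on $\nabla_x\check g$, we get $\Op(p\cdot\nabla_xg)$. When it acts on $\varphi_\ell$, we gain a factor $\hbar/\ell=\ell$.

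Since $-\nabla\phi_\ell=\eta*\eta*E$ and $E$ is Lipschitz, we have
$$\phi_\ell(y)-\phi_\ell(y')=-E(x)\cdot u+O(\ell|u|)\qquad\text{for }|y-x|,|y'-x|\le\ell.$$
It follows that the kernel of
$$\frac i\hbar\big[-\hbar^2\Delta/2+\phi_\ell,G\big]-\Op(p\cdot\nabla_xg+E\cdot\nabla_pg)$$
is bounded by $CM_0\ell\,\kappa_5(u)$. By Schur's test, this operator has norm at most $CM_0\ell$. It contributes at most $CM_0\ell\int m$ to $\mathcal R$.

\subsubsection*{Step 2. The singular term}
In terms of creation and annihilation operators,
$$[W_v,\Sigma(G)]=h^3\int_\Lambda a_x^*\,\Sigma\big([v(\cdot-x),G]\big)\,a_x\,dx.$$
By~\eqref{eq:Pauli}, the contribution of $h^3W_v$ is at most $CM_0\ell\int m$, provided that
\begin{equation}\label{eq:sing}
\big\|[v(\cdot-x),G]\big\|_1\le CM_0\,\ell\,\hbar^{-2}.
\end{equation}
To prove~\eqref{eq:sing} we may take $x=0$. Split $v=v_0+v_1$ with a smooth cut-off, so that $v_0$ is supported in $|y|\le2\hbar$ and
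$$|\partial^\beta v_1(y)|\le C(|y|+\hbar)^{-1-|\beta|}\,\one(|y|\le4\ell).$$
Then $\|(\hbar\partial)^\beta\nabla v_1\|_{L^1}\le C\ell$, and hence
$$\int\big|(\hbar\partial_{y,u})^\beta\big(v_1(y)-v_1(y-u)\big)\big|\,dy\le C\ell\,(\hbar+|u|).$$
By~\eqref{eq:kernel} and~\eqref{eq:trace}, $v_1$ satisfies~\eqref{eq:sing}. For $v_0$, take a smooth cut-off $\chi_0$ on the scale $\hbar$ which equals one on its support. Hardy's inequality and~\eqref{eq:trace} give
$$\|v_0G\|_1\le\|v_0(1-\hbar^2\Delta)^{-1}\|\;\|(1-\hbar^2\Delta)\chi_0G\|_1\le CM_0\hbar^{-1}.$$
The adjoint $Gv_0$ has the same trace norm, and~\eqref{eq:sing} follows.

\subsubsection*{Step 3. The field energy}
Define the vector-valued operator $J_x$ by its kernel
$$J_x(y,y')=-\frac{iu}\hbar\,G(y,y')\int_0^1\eta(x-y'-ru)\,dr.$$
Then $\frac i\hbar[\eta(x-\cdot),G]=\dv_xJ_x$. Since $\eta*\mu(x)=h^3\Sigma(\eta(x-\cdot))$, we get
$$\frac i\hbar[\cE,\Sigma(G)]=-\nabla w*\dv\big(h^3\Sigma(J)\big).$$
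The operator $-\nabla w*\dv$ is the orthogonal projection onto gradients, and $\cE$ is a gradient. Thus we have the exact identity
\begin{equation}\label{eq:field}
\frac i\hbar\Big\langle\Big[\frac12\int|\cE|^2,\Sigma(G)\Big]\Big\rangle_\Gamma=\re\int\big\langle\cE(x)\cdot h^3\Sigma(J_x)\big\rangle_\Gamma\,dx.
\end{equation}

We compare $J_x$ with $J_x'=\Op(\eta_0(x-\cdot)\nabla_pg)$. Both kernels are integrals of $-\frac{iu}\hbar\check g(x',u)$ over $|x'-x|\le C\ell$, against smooth weights. By~\eqref{eq:kernel}, the error made in replacing $\check g(x',u)$ by $\check g(x,u)$ carries a factor $\ell$. After this replacement the difference of the kernels is
$$-\frac{iu}\hbar\,\check g(x,u)\;\ell^{-3}\,\Xi\Big(\frac{y-x}\ell,\frac{y'-x}\ell\Big),$$
with a fixed function $\Xi\in C_c^\infty(\R^6)$. This function vanishes on the diagonal, because $\eta=\eta_0*\varphi_\ell^2$. The last factor is therefore $O(|u|/\ell)=O(\ell|u|/\hbar)$, and each derivative $\hbar\partial$ acting on it produces a factor $\ell$. Altogether, for $|\beta|\le8$,
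$$|(\hbar\partial_{y,y'})^\beta(J_x-J_x')(y,y')|\le CM_0\,\ell^{-2}\,\one(|y-x|\le C\ell)\,\kappa_4(u).$$
By~\eqref{eq:trace} and~\eqref{eq:Pauli}, $\|h^3\Sigma(J_x-J'_x)\|\le CM_0\ell$. Both operators vanish outside a set of $x$ of volume at most $CP^3\cV$. By the Cauchy--Schwarz inequality, we may replace $J_x$ by $J'_x$ in~\eqref{eq:field} at the cost of $CM\ell\,\cV^{1/2}\|\cE\|_\Gamma$.
\end{proof}

\section{Free energy \& convergence to the Vlasov--Poisson equation}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let
$$\delta=\hbar^{1/14},\qquad P=C_0|\log\eps|^{1/2},\qquad \eps_1=P^{17}\eps.$$
We take $C_0$ so large that $P\ge R_0$, and that all the terms $e^{-cP^2}$ below are at most $\eps$. Note that $\ell=\delta^7$, $\delta\le\eps$ and $\eps_1\le C$. We abbreviate $\cH=\cH(\Gamma(t))$ and $\|\cE\|=\|\cE\|_{\Gamma(t)}$.

\subsubsection*{Step 1. Truncation of the dispersion relation}
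At large momenta we replace $K$ by the physical kinetic energy, whose variation is compensated by that of $W$. Let $0\le\chi_P\le1$ be a smooth function of $|z|/P$, equal to one for $|z|\le2P$ and to zero for $|z|\ge3P$. Let $\zeta_\delta$ be a standard mollifier of radius $\delta$ in $(x,p)$. We set
$$g_0=\chi_P\,(K-|z|^2/2),\qquad g=\zeta_\delta*g_0,\qquad\widetilde K=|z|^2/2+g.$$
Then $g$ is supported in $|z|\le4P$, and
\begin{equation}\label{eq:g}
|\nabla_{x,p}g|\le C\omega,\qquad\|g\|_{C^7}\le CP^2\delta^{-6}.
\end{equation}
The vector field $(p,E)$ is Lipschitz, so $|\cL g-\zeta_\delta*\cL g_0|\le C\delta\omega$. For $|z|\le2P$ we have $\cL g_0=-\cL(|z|^2/2)$, whose gradient is $O(\omega)$. Therefore, if $C_0$ is large enough,
\begin{equation}\label{eq:Ktilde}
\begin{cases}
|\widetilde K-K|+|\cL\widetilde K|\le C\delta\omega&\text{for }|z|\le P,\\
c\,\omega^2\le\widetilde K\le C\omega^2,\quad|\cL\widetilde K|\le C\omega^2&\text{for }|z|\ge P.
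\end{cases}
\end{equation}

Define $\widetilde\cH=\cH+\int(\widetilde K-K)m$ and $\widetilde\cF=\widetilde\cH+\langle\cD\rangle_{\Gamma(t)}$. We can write
$$\widetilde\cH=\int\big(\widetilde Km-\theta s(m)+\psi(K)\big)+\theta\Big(\int s(m)-h^3S(\Gamma)\Big),$$
where the last term is non-negative. The same formula holds for $\cH$, with $K$ in place of $\widetilde K$. We compare the integrands by~\eqref{eq:Ktilde} for $|z|\le P$ and by~\eqref{eq:far} for $|z|\ge P$. This gives $c\cH-C\eps_1\cV\le\widetilde\cH\le C\cH+C\eps_1\cV$. With Lemma~\ref{lem:coer} we obtain
\begin{equation}\label{eq:equiv}
c\max\big(\cF,\ \cH+\|\cE\|^2\big)-C\eps_1\cV\le\widetilde\cF\le C\cF+C\eps_1\cV.
\end{equation}

We also need the function $r(x)=\int f\,\nabla_p\widetilde K\,dp$. It is small because
$$\int F_\theta(\widetilde K)\nabla_p\widetilde K\,dp=-\int\nabla_p\psi(\widetilde K)\,dp=0.$$
Indeed, $|F_\theta(\widetilde K)-f|$ is at most $\nu(K,C\delta\omega)$ for $|z|\le P$, and at most $Ce^{-c|z|^2}$ elsewhere. By~\eqref{eq:nu},
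\begin{equation}\label{eq:r}
\|r\|_{L^2(\Lambda)}^2\le C\big(P^9\delta^2+e^{-cP^2}\big)\cV\le C\eps_1\cV.
\end{equation}

\subsubsection*{Step 2. Time derivative}
The identities below are first derived for fixed $N$, where $H$ has form domain $H^1$ and the commutators of Section~\ref{sec:comm} are bounded. They are then integrated in time and summed over $N$. This is legitimate because $W\ge-CN$, so that the kinetic energy, $\langle W\rangle$ and $\|\cE\|$ are bounded in terms of conserved quantities.

The entropy $S(\Gamma(t))$ is constant. So is $\int\psi(K)$, by Liouville's theorem. By~\eqref{eq:moments} and the conservation of $H$ and $N$, the sum $\int\frac12|p|^2m+h^3\langle W\rangle$ is constant as well. Hence
$$\widetilde\cF=\text{const}+\int gm-\int\phi\rho_\gamma+\frac12\int\phi\rho_f,$$
plus the term $\int\frac12|x|^2m$ when $\Lambda=\R^3$. By~\eqref{eq:moments}, the derivative of this additional term is exactly $\int x\cdot p\,m$.

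The continuity equations for $\rho_\gamma$ and $\rho_f$ give
$$\frac d{dt}\Big(-\int\phi\rho_\gamma+\frac12\int\phi\rho_f\Big)=\int E\cdot j_\gamma-\int j_f\cdot\nabla w*(\rho_\gamma-\rho_f).$$
We have $\|E-\eta_0*E\|_{L^\infty}\le C\ell$ and $\int|j_\gamma|\le\int\omega^2m$. Newton's theorem also gives $\|\nabla w-\nabla w*\eta*\eta_0\|_{L^1}\le C\ell$. By~\eqref{eq:moments} and~\eqref{eq:tail}, the right side equals
$$\int E\cdot p\,m\,dz+\int(\eta_0*j_f)\cdot\langle\cE\rangle\,dx+O\big(\ell(\cH+\cV)\big).$$

To differentiate $\int gm$ we use Proposition~\ref{prop:comm}, in which $M\ell\le C\eps_1$ by~\eqref{eq:g}. We add the contributions, and use the definition~\eqref{eq:X} together with $j_f+\int f\nabla_pg\,dp=r$. The result is the many-body version of~\eqref{eq:formal}:
\begin{multline}\label{eq:deriv}
\frac{d\widetilde\cF}{dt}=\int(\cL\widetilde K)\,m\,dz+\re\int\Big\langle\cE(x)\cdot\big(X_x[\nabla_pg]+\eta_0*r(x)\big)\Big\rangle\,dx\\
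+O\big(\eps_1(\cH+\|\cE\|^2+\cV)\big).
\end{multline}

\subsubsection*{Step 3. Gr\"onwall's inequality}
By~\eqref{eq:Ktilde} and~\eqref{eq:tail}, the first term in~\eqref{eq:deriv} is at most $C\cH+C\eps_1\cV$. For the second term we apply Theorem~\ref{thm:LT} to each component of $\nabla_pg$, and we use~\eqref{eq:r}. It is at most $C\|\cE\|\,(P^3\cH+\eps_1\cV)^{1/2}$. Hence, by~\eqref{eq:equiv},
$$\frac{d\widetilde\cF}{dt}\le CP^{3/2}\big(\cH+\|\cE\|^2+\eps_1\cV\big)\le CP^{3/2}\big(\widetilde\cF+C\eps_1\cV\big).$$
Initially $\widetilde\cF\le C\eps_1\cV$, so $\widetilde\cF\le C\eps_1e^{CP^{3/2}}\cV$ on $[0,T]$. Since $P^{3/2}\le C|\log\eps|^{3/4}$, this proves the first bound in~\eqref{eq:stab}. It also shows that
\begin{equation}\label{eq:small}
\cH+\|\cE\|^2\le C\eps^{3/4}\cV.
\end{equation}

\subsubsection*{Step 4. Bound on the distance}
By Lemma~\ref{lem:LT} and the Cauchy--Schwarz inequality in $x$,
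$$\int|m-f|\le CP^3(\cH\cV)^{1/2}+C\cH+C\eps\cV\le C\eps^{1/3}\cV.$$
It remains to estimate $Y=h^3\tr(\gamma-\Op(f))^2$. Both operators lie between $0$ and $1$, so
$$Y\le\int(m-2mf+f)\le\int|m-f|+2\int f(1-f).$$
The last integral is at most $C\theta\cV$, by~\eqref{eq:DOS2} and~\eqref{eq:reg}. This settles the case $\theta\le\eps^{1/3}$.

For $\theta>\eps^{1/3}$, consider the functional
$$\cG(\gamma')=h^3\tr\big(\Op(K)\gamma'-\theta s(\gamma')\big)+\int\psi(K),\qquad0\le\gamma'\le1.$$
By~\eqref{eq:BL}, it is non-negative and $\cG(\gamma)\le\cH$. The Husimi function $m'$ of $\Op(f)$ is the convolution of $f$ with the probability kernel $h^{-3}|\langle\varphi_z,\varphi_{z'}\rangle|^2$. From~\eqref{eq:BL}, \eqref{eq:overlap} and~\eqref{eq:reg} we get, for every $\theta\in[0,1]$,
\begin{equation}\label{eq:Opf}
\cG(\Op(f))\le\int K(m'-f)\le C\ell\int\omega f\le C\ell\cV.
\end{equation}
The function $-s(\lambda)-2\lambda^2$ is convex. Comparing with the midpoint of $\gamma$ and $\Op(f)$, we find $\theta Y\le\cG(\gamma)+\cG(\Op(f))\le C\eps^{3/4}\cV$, by~\eqref{eq:small}. Hence $Y\le C\eps^{1/3}\cV$ in this case too.
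\end{proof}

\section{Regular solutions \& equilibrium initial states}\label{sec:data}

We first check that regular solutions exist, with constants independent of the volume.

\begin{proposition}[Regular solutions]\label{prop:VP}
Let $K_0$ satisfy the bounds imposed on $K$ in~\eqref{eq:reg}. For the extended gas, assume that $K_0$ is $\Z^3$-periodic and that $L$ is an integer. Then~\eqref{eq:VP} has a global solution $f=F_\theta(K)$ with $K(0)=K_0$, which does not depend on $L$. It is regular on every interval $[0,T]$ on which~\eqref{eq:DOS} holds for some $A$. In particular, it is regular on every $[0,T]$ if $\theta>0$.

If $\theta=0$ and $K_0=|p|^2/2+V$ with $V$ as in Theorem~\ref{thm:main}, the solution can be chosen so that~\eqref{eq:DOS} holds for some $T>0$.
\end{proposition}

\begin{proof}
A solution on the unit torus is a solution on every torus with integer side, with the same $\phi$. We may thus take $L=1$.

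We use the following theorem, due to Lions and Perthame~\cite{LPerthame} in $\R^3$ and to Pallard~\cite{Pallard} on the torus. If $0\le f_0\in L^1\cap L^\infty$ has finite moments in $p$ of all orders, then~\eqref{eq:VP} has a global bounded weak solution whose moment of order $7$ is locally bounded in time.

On $[0,T]$, the density of this solution is bounded in $L^1\cap L^{10/3}$, so $E$ is bounded in $L^\infty\cap W^{1,10/3}$. By the DiPerna--Lions theorem for Sobolev vector fields~\cite{DL}, $f$ is transported by the flow of $(p,E)$. This flow changes $1+|z|$ by a bounded factor, hence $f\le Ce^{-c|z|^2}$ and $\rho_f$ is bounded. Therefore $E$ is log-Lipschitz, and the flow and its inverse are H\"older continuous. We define $K$ by transporting $K_0$.

The density $\rho_f$ is then H\"older continuous in $x$. For $\theta>0$ this follows from the smoothness and decay of $F_\theta$. For $\theta=0$ it follows from~\eqref{eq:DOS}. By Schauder's estimates, $E$ is Lipschitz. So is the flow, which gives~\eqref{eq:reg}.

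For the last statement we construct a local solution, and then continue it as above. Consider the fields which are continuous in time and satisfy $\|E(t)\|_{W^{2,\infty}}\le B$ on $[0,T]$, with the uniform distance. For such a field, let $K$ be transported by its flow and put $\rho(t,x)=|\{p:K(t,x,p)<0\}|$. Let $T$ be small, depending on $B$. Then $\{K\le2\}$ stays in a fixed bounded region. There, the derivatives of $K$ of order at most two are bounded independently of $B$, and $\nabla_p^2K\ge1/2$.

Fix $(t,x)$, and use polar coordinates around the point where $K(t,x,\cdot)$ takes its minimum $-d$. The radial derivative of $K$ is comparable to the radius, which proves~\eqref{eq:DOS}. We claim that, for $|y|\le1$,
\begin{equation}\label{eq:second}
|\rho(x+y)+\rho(x-y)-2\rho(x)|\le C|y|^{3/2}.
\end{equation}
Let $C_1$ be a large constant. If $d\le C_1|y|$, each of the three terms is $O(|y|^{3/2})$. Otherwise the Fermi surfaces at $x$ and $x\pm y$ are radial graphs, with radii $R$ and $R_\pm$ of order $\sqrt d$. Taylor's formula gives
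$$|R_\pm-R|\le C|y|d^{-1/2},\qquad|R_++R_--2R|\le C|y|^2d^{-3/2}.$$
Hence $|R_+^3+R_-^3-2R^3|\le C|y|^2d^{-1/2}\le C|y|^{3/2}$, and integrating over the angles proves~\eqref{eq:second}.

By~\eqref{eq:second}, $\rho$ is bounded in $C^{1,1/2}$. So $-\nabla w*\rho$ is bounded in $W^{2,\infty}$ independently of $B$, and we choose $B$ larger than this bound. For two fields $E$ and $E'$, condition~\eqref{eq:DOS} gives $\|\rho-\rho'\|_{L^\infty}\le CT\|E-E'\|_{L^\infty}$. The map $E\mapsto-\nabla w*\rho$ is thus a contraction for small $T$, and its fixed point gives the local solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be given by Proposition~\ref{prop:VP}, and let $T^*$ be the supremum of the times $T$ for which~\eqref{eq:DOS} holds. We have to bound the initial relative free energy.

Let $\Gamma'$ be the gauge-invariant quasi-free state with density matrix $\gamma'=\Op(f_0)$. Then $\cH(\Gamma')=\cG(\gamma')\le C\ell\cV$, by~\eqref{eq:Opf}. Its density is $\eta_0*\rho_{f_0}$. With $\sigma=\eta_0*\rho_{f_0}-\rho_{f_0}$, Wick's theorem gives
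$$\langle\cD\rangle_{\Gamma'}=\frac12\int\sigma\,(w*\sigma)-\frac{h^6}2\iint w(x-y)|\gamma'(x,y)|^2\,dx\,dy.$$
The first term is at most $C\ell^2\|\rho_{f_0}\|_{L^2}^2$, by Plancherel's formula. The second is at most $Ch^3\cV$, since $w\ge-C$. Hence $\cF(\Gamma',f_0)\le C\ell\cV$.

Next, $|\eta_0*V-V|\le C\hbar$ because $\eta_0$ is even. By~\eqref{eq:moments}, every state of finite energy satisfies
$$\cF(\Gamma,f_0)=h^3\big(\langle H+\Sigma(U)\rangle_\Gamma-\theta S(\Gamma)\big)+c_0+O\Big(\hbar\int m\Big),$$
where $c_0$ does not depend on $\Gamma$. The minimality of $\Gamma(0)$, together with~\eqref{eq:tail} and Lemma~\ref{lem:coer}, gives
$$\cF(\Gamma(0),f_0)\le C\ell\cV+C\hbar\,\cF(\Gamma(0),f_0).$$
For small $\hbar$ we conclude that $\cF(\Gamma(0),f_0)\le C\sqrt\hbar\,\cV\le\hbar^{1/14}\cV$. Theorem~\ref{thm:stab} with $\eps=\hbar^{1/14}$ gives the result.
\end{proof}

\begin{thebibliography}{99}
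\small
\bibitem{BJPSS} N. Benedikter, V. Jak\v si\'c, M. Porta, C. Saffirio, B. Schlein, \emph{Mean-field evolution of fermionic mixed states}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta, B. Schlein, \emph{Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit}, arXiv:2610.25262.
\bibitem{BPS} N. Benedikter, M. Porta, B. Schlein, \emph{Mean-field evolution of fermionic systems}, Comm. Math. Phys. 331 (2014).
\bibitem{Berezin} F. A. Berezin, \emph{Covariant and contravariant symbols of operators}, Math. USSR Izv. 6 (1972).
\bibitem{Brenier} Y. Brenier, \emph{Convergence of the Vlasov--Poisson system to the incompressible Euler equations}, Comm. Partial Differential Equations 25 (2000).
\bibitem{BJW} D. Bresch, P.-E. Jabin, Z. Wang, \emph{Mean field limit and quantitative estimates with singular attractive kernels}, Duke Math. J. 172 (2023).
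\bibitem{CLS} J. J. Chong, L. Lafleche, C. Saffirio, \emph{From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials}, J. Eur. Math. Soc. 26 (2024).
\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{EESY} A. Elgart, L. Erd\H os, B. Schlein, H.-T. Yau, \emph{Nonlinear Hartree equation as the mean field limit of weakly coupled fermions}, J. Math. Pures Appl. 83 (2004).
\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, \emph{A positive density analogue of the Lieb--Thirring inequality}, Duke Math. J. 162 (2013).
\bibitem{FPS} L. Fresta, M. Porta, B. Schlein, \emph{Effective dynamics of extended Fermi gases in the high-density regime}, Comm. Math. Phys. 401 (2023).
\bibitem{GP} F. Golse, T. Paul, \emph{Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction}, Comm. Pure Appl. Math. 75 (2022).
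\bibitem{GS} G. M. Graf, J. P. Solovej, \emph{A correlation estimate with applications to quantum systems with Coulomb interactions}, Rev. Math. Phys. 6 (1994).
\bibitem{GLW} G. Guo, H. Liang, Z. Wang, \emph{Quantum relative entropy and the mean-field limit}, arXiv:2605.08652.
\bibitem{JW} P.-E. Jabin, Z. Wang, \emph{Mean field limit and propagation of chaos for Vlasov systems with bounded forces}, J. Funct. Anal. 271 (2016).
\bibitem{LS} M. Lewin, J. Sabin, \emph{The Hartree equation for infinitely many particles. I. Well-posedness theory}, Comm. Math. Phys. 334 (2015).
\bibitem{LS2} M. Lewin, J. Sabin, \emph{The Hartree and Vlasov equations at positive density}, Comm. Partial Differential Equations 45 (2020).
\bibitem{Lieb} E. H. Lieb, \emph{The classical limit of quantum spin systems}, Comm. Math. Phys. 31 (1973).
\bibitem{LPaul} P.-L. Lions, T. Paul, \emph{Sur les mesures de Wigner}, Rev. Mat. Iberoamericana 9 (1993).
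\bibitem{LPerthame} P.-L. Lions, B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991).
\bibitem{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).
\bibitem{NY} B. Nachtergaele, H.-T. Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Comm. Math. Phys. 243 (2003).
\bibitem{NS} H. Narnhofer, G. L. Sewell, \emph{Vlasov hydrodynamics of a quantum mechanical model}, Comm. Math. Phys. 79 (1981).
\bibitem{Pallard} C. Pallard, \emph{Moment propagation for weak solutions to the Vlasov--Poisson system}, Comm. Partial Differential Equations 37 (2012).
\bibitem{PRSS} M. Porta, S. Rademacher, C. Saffirio, B. Schlein, \emph{Mean field evolution of fermions with Coulomb interaction}, J. Stat. Phys. 166 (2017).
\bibitem{Seiringer} R. Seiringer, \emph{A correlation estimate for quantum many-body systems at positive temperature}, Rev. Math. Phys. 18 (2006).
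\bibitem{Serfaty} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
\bibitem{Spohn} H. Spohn, \emph{On the Vlasov hierarchy}, Math. Methods Appl. Sci. 3 (1981).
\bibitem{Wehrl} A. Wehrl, \emph{General properties of entropy}, Rev. Mod. Phys. 50 (1978).
\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991).
\end{thebibliography}

\end{document}
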